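\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\Lev}{\mathrm{Lev}}
\newcommand{\Post}{\mathrm{Post}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\par\bigskip}

\begin{document}

\begin{center}
{\LARGE\bf Murphy's law for codimension 3 level algebras\\[4pt]
and codimension 4 Gorenstein algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
ABSTRACT. Families of codimension 3 level algebras can be arbitrarily singular, already in type 2. We prove that, for each $t\geq 2$, every singularity of finite type over $\mathbb{Z}$ occurs, up to nilpotents and smooth parameters, on a scheme parametrizing the level algebras of codimension 3 and type $t$ with a given $h$-vector.\\
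In particular, these schemes can have generically non-reduced components, and in every positive characteristic some of these algebras have no graded lift to characteristic zero.\\
In the second part of the paper we prove that every singularity, nilpotents included, occurs for Gorenstein algebras of any given codimension $r\geq 4$. Both ranges are sharp, because the parameter schemes are known to be smooth in codimension 2 and for Gorenstein algebras of codimension 3.

\bigskip\bigskip

A basic question about level algebras is how much of the theory of codimension 3 Gorenstein algebras survives when the type or the codimension goes up. The question has a numerical side, concerning $h$-vectors, and a structural side, concerning the families of algebras that share an $h$-vector. This paper is about the structural side.

We begin with the definitions. Let $k$ be an algebraically closed field of any characteristic, let $R=k[x_1,\dots,x_r]$, and let $A=R/I$ be a standard graded artinian algebra. Its {\it $h$-vector} is $h=(h_0,\dots,h_e)$, with $h_i=\dim_kA_i$ and $h_e>0$, and its {\it codimension} is $h_1$, which we take to be $r$. The algebra is {\it level of type $t$} if its socle is $A_e$ and $h_e=t$. It is {\it Gorenstein} if moreover $t=1$. By Macaulay duality (see [IK]), a level algebra of type $t$ is given by a surjection $\lambda:R_e\to k^t$, and $I_i$ is the kernel of the {\it catalecticant} map
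$$R_i\longrightarrow \mathrm{Hom}(R_{e-i},k^t),\qquad f\mapsto (g\mapsto\lambda(fg)).$$
The level algebras with $h$-vector $h$ form an open subscheme $\Lev(h)$ of the multigraded Hilbert scheme of [HS]. We regard it as a scheme over $\mathbb{Z}$.

To compare singularities, let $\Lambda=k$ in characteristic zero, and let $\Lambda$ be the ring of Witt vectors of $k$ otherwise. If $X$ is a scheme of finite type over $\mathbb{Z}$ and $x\in X(k)$, we write $\Oh_{X,x}$ for the completed local ring of $X_\Lambda$ at $x$. We abbreviate $\Oh_{\Lev(h),A}$ to $\Oh_A$; this ring governs the graded flat deformations of $A$. Two complete local $\Lambda$-algebras are {\it equivalent}, written $\sim$, if they become isomorphic after adjoining finitely many power series variables to each. Following Vakil [Va], we say that a class of algebras satisfies {\it Murphy's law} if every $\Oh_{X,x}$ is equivalent to $\Oh_A$ for some $A$ in the class.

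\medskip
In two cases the theory is complete. In codimension 2, the schemes $\Lev(h)$ are smooth ([Ia]; see [MS] over $\mathbb{Z}$). For Gorenstein algebras of codimension 3, the structure theorem of Buchsbaum and Eisenbud [BE] led to Stanley's characterization of the $h$-vectors [St]. It also led to the theorems of Diesel [Di] and Kleppe [Kl1] that, in characteristic zero, $\Lev(h)$ is irreducible and smooth.

Zanello [Za] showed that unimodality and the Weak Lefschetz Property both fail for codimension 3 level algebras of higher type, and he singled out type 2 as the next case to understand. The other borderline case discussed there is that of Gorenstein algebras of codimension 4. In both settings $\Lev(h)$ can be reducible: see [Kl3] and [BI] for level algebras of codimension 3, and [Bo] and [IS] for Gorenstein algebras. Kleppe [Kl2] also found non-reduced families of Gorenstein algebras. With more variables, and with no condition on the socle, Erman [Er] proved Murphy's law for Hilbert function strata. Jelisiejew [Je] proved it up to retraction for the Hilbert scheme of points of $\mathbb{A}^{16}$.

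\medskip
We show that the good behavior ends completely in the two borderline cases. For each $t\geq2$, level algebras of codimension 3 and type $t$ satisfy Murphy's law up to nilpotents (Theorem 8). For each $r\geq 4$, Gorenstein algebras of codimension $r$ satisfy Murphy's law exactly (Theorem 14). So in neither case can there be a structure theorem that describes all deformations by free parameters, as the theorems of Hilbert--Burch and Buchsbaum--Eisenbud do.

Two of our tools are familiar. The passage from zero-dimensional schemes to algebras of large socle degree is used in [IK], [Bo], [Kl2] and [Kl3]. The fact that a Hilbert function detects curves containing many points goes back to Gotzmann [Go] and Davis [Da]. The main difficulty lies in codimension 3, where a Hilbert function does not directly detect that several lines pass through one point. We force this by placing a curvilinear scheme at the point and filtering it in two different ways.

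\medskip
We first fix the language of deformations. A {\it test ring} is an artinian local $\Lambda$-algebra $(B,\mathfrak{m})$ with residue field $k$. A {\it deformation} is a flat deformation over a test ring, and is indicated by a subscript $B$. All our deformation functors come from $k$-points of schemes of finite type, so they are pro-representable, and we apply the symbol $\sim$ to them as well. A morphism of functors is {\it smooth} if it has the lifting property for surjections $B'\to B$. In that case its source and target are equivalent ([Sc], Proposition 2.5).

Our starting point is the universality theorem of Mn\"ev and Sturmfels, in its scheme-theoretic form. Given finitely many distinct points $P_a$ and distinct lines $L_b$ in $\PP^2_k$, let $\Inc$ be the functor of their deformations that preserve all the incidences $P_a\in L_b$.

\head{Lemma 1} ([LV], Theorem 1.1; see also [La]). {\it For every $X$ and $x$ as above, there is a configuration with $\Inc\sim\Oh_{X,x}$. We may assume that each of its lines contains one of its points, and that each of its points lies on one of its lines.}

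\medskip
(In [LV] four of the points are fixed as a projective frame. Releasing them, or discarding points that lie on no line, only changes the number of smooth parameters.)

A map of finite free $B$-modules has {\it constant rank} if its cokernel is free. Its kernel is then a direct summand, and reduces modulo $\mathfrak m$ to the kernel of the reduced map. A map whose reduction is injective or surjective has constant rank. We will use two elementary facts repeatedly.

\head{Lemma 2.} {\it {\rm i).} Let $F$ be a finitely generated graded free module over $B[x_1,\dots,x_r]$, and let $K\subseteq F\otimes k$ be a graded submodule of Castelnuovo--Mumford regularity at most $j$. Let $V\subseteq F$ be a graded submodule such that, for $i\leq j+1$, $V_i$ is a direct summand of $F_i$ reducing to $K_i$. If $V'$ is the submodule generated by $V_{\leq j}$, then $F/V'$ is a deformation of $(F\otimes k)/K$.

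{\rm ii).} Let $\phi:V\to U$ be a map of finite free $B$-modules that sends a direct summand $V'$ into a direct summand $U'$. Let $\phi':V'\to U'$ and $\phi'':V/V'\to U/U'$ be the induced maps. If $\phi''\otimes k$ is injective, then $\phi$ has constant rank if and only if $\phi'$ does.}

\pf i). The minimal generators of $K$ have degree at most $j$, and their syzygies are generated in degree at most $j+1$. Lift the generators to $V$. By Nakayama's lemma, the free module on the lifts surjects onto $V_i$ for $i\leq j+1$. Since $V_i$ is free, all syzygies of degree at most $j+1$ lift. Hence all syzygies lift, which is the usual criterion for flatness.

ii). The map $\phi''$ is split injective. So $\mathrm{coker}\,\phi$ is an extension of the free module $\mathrm{coker}\,\phi''$ by $\mathrm{coker}\,\phi'$.\eop

Let $Z\subset\PP^{r-1}$ be a zero-dimensional scheme of length $|Z|=n$, contained in the chart $x_r\neq0$. We identify forms of degree $j$ with polynomials of degree at most $j$ on this chart, and we put $\omega_Z=\mathrm{Hom}_k(\OO_Z,k)$. A {\it frame of degrees $(a_1,\dots,a_t)$} is a system $w=(w_1,\dots,w_t)$ of generators of the $\OO_Z$-module $\omega_Z$, where $w_i$ is assigned the degree $a_i$. With $F=\bigoplus_i R(-a_i)$, we have maps
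$$\alpha_j:R_j\to\OO_Z,\qquad\qquad \beta_j:F_j\to\omega_Z,\quad (f_i)\mapsto\sum_i f_iw_i .$$
The map $\alpha_j$ is onto for $j\geq n-1$, and the ideal $I_Z$ is $n$-regular. If all the $a_i$ are zero, then $\beta_j$ is also onto for $j\geq n-1$, since its image grows strictly with $j$ until it is all of $\omega_Z$.

Let $\Post(Z)$ be the functor of deformations of $Z$ for which every $\alpha_j$ has constant rank. Let $\Fr(Z,w)$ be the functor of deformations of $(Z,w)$ for which every $\alpha_j$ and every $\beta_j$ has constant rank.

\head{Lemma 3.} {\it Suppose that $w$ is a frame of degrees $(0,\dots,0)$ and that $\alpha_1$ and $\beta_0$ are injective. Let $e\geq 2n$, and let $A$ be the algebra defined by $\lambda=(w_1,\dots,w_t)\circ\alpha_e$. Then $A$ is level of codimension $r$ and type $t$, and $\Oh_A\sim\Fr(Z,w)$.}

\pf The $i$-th catalecticant of $\lambda$ is $\beta_{e-i}^\vee\circ\alpha_i$, over $k$ and over any test ring. For $i\leq e-n+1$ the first factor is split injective, and for $i\geq n-1$ the second is surjective. This gives the codimension and the type. It also shows that all the catalecticants have constant rank if and only if all the $\alpha_j$ and $\beta_j$ do. Thus we get a morphism from $\Fr(Z,w)$ to the functor of graded deformations of $A$. We check that it is smooth.

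Let $B'\to B$ be surjective, let $(Z_B,w_B)$ define $A_B$, and let $A_{B'}=B'[x_1,\dots,x_r]/I'$ lift $A_B$. The ideal of $A$ agrees with $I_Z$ in degrees at most $n+1$. By Lemma 2 i), $I'_{\leq n}$ defines a deformation $Z_{B'}$ of $Z$, which lifts $Z_B$. The map onto $(A_{B'})_e$ factors through $\OO_{Z_{B'}}$. Lifting the given basis of $(A_B)_e$, we obtain a frame $w_{B'}$ that lifts $w_B$.

Since $A$ is level, each $(A_{B'})_i$ is a direct summand of $\mathrm{Hom}(R_{e-i},(A_{B'})_e)$, where $R_{e-i}$ is taken over $B'$. So the catalecticants of $(Z_{B'},w_{B'})$ have constant rank, and their kernels are the $I'_i$. Hence $(Z_{B'},w_{B'})$ is the required lift.\eop

Frames whose elements have different degrees are much easier to control, but they do not directly give level algebras. The next lemma removes this obstacle in the plane, without changing the type.

\head{Lemma 4.} {\it Let $Z\subset\PP^2$ have a frame $w$ of positive degrees $(a_1,\dots,a_t)$, with $t\geq2$. Then there is a level algebra $A$ of codimension 3 and type $t$ with $\Oh_A\sim\Fr(Z,w)$.}

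\pf Let $\Phi:F\to R^t$ be a general homogeneous map. Put $g=\det\Phi$ and $d=\deg g=\sum a_i$. The curve $G=\{g=0\}$ misses $Z$. It is smooth, and the cokernel sheaf $\GG$ of $\Phi$ is a line bundle on it. Indeed, the 1-jets of the entries of $\Phi$ at a given point are arbitrary, and a failure of either property at that point has codimension at least 3. We have exact sequences
$$0\to R_{j-d}\stackrel{g}{\to} R_j\to H^0(\OO_G(j))\to0,\qquad
0\to F_j\stackrel{\Phi}{\to} R_j^t\to H^0(\GG(j))\to 0. \eqno(1)$$

Choose $\theta\geq d$ such that $\alpha_{j-d}$ and $\beta_j$ are onto for $j\geq\theta$. Let $Y$ be a large set of general points of $G$. Since $G$ is integral, restriction to $Y$ has maximal rank on $H^0(\OO_G(j))$ and on $H^0(\GG(j))$ for every $j$. We take $Y$ large enough that both restrictions are injective for $j\leq\theta+2$.

Define a frame $w'$ of degrees $(0,\dots,0)$ on $Z\sqcup Y$ as follows. On $Z$, where $\Phi$ is invertible, require $w=w'\Phi$. On $Y$, use the map $\OO^t\to\GG\to\GG\otimes\OO_Y$ and a chosen isomorphism $\GG\otimes\OO_Y\cong\omega_Y$. Let $\alpha'_j,\beta'_j$ be the associated maps. By (1), $\alpha'_1$ and $\beta'_0$ are injective. By Lemma 3, it suffices to prove that $\Fr(Z\sqcup Y,w')\sim\Fr(Z,w)$.

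Deform $Z$, $w$, $\Phi$, the points $Y\subset G$ and the isomorphism, and define $w'_B$ in the same way. The sequences (1) remain exact. If restriction to $Y$ is injective in degree $j$, Lemma 2 ii) shows that $\alpha'_j$ has constant rank exactly when $\alpha_{j-d}$ does. If it is not injective, then it is onto and $j>\theta$, so $\alpha'_j$ and $\alpha_{j-d}$ are both onto. The same argument applies to $\beta'_j$ and $\beta_j$. Thus
$$(Z_B,w_B)\in\Fr(Z,w)\iff (Z_B\sqcup Y_B,w'_B)\in\Fr(Z\sqcup Y,w').$$
Let $\mathcal P$ be the functor of those deformations of all the data for which these conditions hold. It is smooth over $\Fr(Z,w)$, because $\Phi$ deforms freely and $G$ is smooth.

It remains to see that $\mathcal P$ is smooth over $\Fr(Z\sqcup Y,w')$. Take an element of the latter. The module $K=\Phi(\ker\beta)$ is $(\theta+1)$-regular, and it agrees with $\ker\beta'$ in degrees at most $\theta+2$. By Lemma 2 i), the deformed map $\beta'$ factors through a deformation of the quotient $\OO^t\to\GG\oplus\omega_Z$. The two summands have disjoint supports, so we obtain a deformation $\OO^t\to\GG_B$ through which $w'_B|_{Y_B}$ factors.

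The kernel $\mathcal F_B$ of $\OO^t\to\GG_B$ is uniquely determined: it is generated by the sections of degree $\theta$ that $\beta'$ sends to zero on $Y_B$. It is a deformation of $\bigoplus\OO(-a_i)$. Line bundles on $\PP^2$ have no $H^1$, so $\mathcal F_B\cong\bigoplus\OO(-a_i)$, and such isomorphisms lift along surjections of test rings. Choosing one gives $\Phi_B$. Its determinant kills $\GG_B$, hence vanishes on $Y_B$, and the remaining data are then determined. So the morphism is smooth.\eop

When the degrees of a frame are far apart, it just records a filtration of $\omega_Z$.

\head{Lemma 5.} {\it Let $0=Q_0\subset Q_1\subset\dots\subset Q_t=\omega_Z$ be submodules with cyclic quotients $Q_i/Q_{i-1}\cong\OO_{W_i}$. Let $w_i\in Q_i$ generate the $i$-th quotient, and give it the degree $a_i=i(n+1)$. Then $\Fr(Z,w)$ is smooth over the functor of deformations of $Z$ and of the filtration, with all quotients flat, such that
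$$Z_B\in\Post(Z)\quad\hbox{and}\quad W_{i,B}\in\Post(W_i)\ \hbox{ for all } i.$$}
\pf Over $k$, the maps $\beta_j$ have image $Q_i$ for $j=a_i+n-1$ and $j=a_i+n$. If the ranks are constant over $B$, these two images are nested direct summands of equal rank, so they coincide. They therefore form an $\OO_{Z_B}$-submodule $Q_{i,B}$ deforming $Q_i$, namely the one generated by $w_1,\dots,w_i$.

Conversely, suppose that a deformed filtration is given, and choose any lifts $w_i\in Q_{i,B}$. For $a_i\leq j\leq a_i+n$, the image of $\beta_j$ contains $Q_{i-1,B}$. Modulo this submodule, it is the image of the map $\alpha_{j-a_i}$ for $W_{i,B}$. So $\beta_j$ has constant rank exactly when that map does. The choice of the $w_i$ is unobstructed, which proves smoothness.\eop

We next compute $\Post(W)$ for certain schemes $W\subset\PP^2$. By a {\it jet} of length $c$ we mean a scheme $\Gamma=\{\xi=\eta^c=0\}$, where $(\xi,\eta)$ are affine coordinates centered at its support. Every deformation $\Gamma_B$ lies on a unique curve $\Delta=\{\xi=p(\eta)\}$ with $p\in\mathfrak m[\eta]$ of degree less than $c$. On $\Delta$ it is the divisor of a monic polynomial in $\eta$ of degree $c$. Let $M$ be a line through the support, other than $\xi=0$. Then a deformation $M_B$ cuts on $\Delta$ a divisor of degree one, which we denote by $[M_B]$.

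Let $W$ be a disjoint union of jets. Let $M_1,\dots,M_s$ be a sequence of lines, with repetitions allowed, none of which is the line $\xi=0$ of one of the jets. Put $W^0=W$, and let $W^i$ be the residual scheme of $W^{i-1}$ with respect to $M_i$. We call the sequence {\it steep for $W$} if $W^s=\emptyset$ and
$$|W^{i-1}\cap M_i|\geq|W^i|+3\qquad\hbox{for all } i. \eqno(2)$$
For a jet $\Gamma$ of $W$ of length $c$, let $J(\Gamma)$ be the set of the first $c$ indices $i$ for which $M_i$ passes through its support.

\head{Lemma 6.} {\it Suppose that the sequence is steep for $W$. A deformation $W_B$ belongs to $\Post(W)$ if and only if there are deformations $M_{i,B}$ of the lines such that
$$\Gamma_B=\sum_{i\in J(\Gamma)}[M_{i,B}]\qquad\hbox{for every jet }\Gamma\hbox{ of }W.$$
These deformations of the lines are unique.}

\pf Let $\ell$ be an equation of $M_1$, and put $\nu=|W\cap M_1|$. We claim that $W_B\in\Post(W)$ if and only if there are $\ell_B$ and $W^1_B\in\Post(W^1)$ with $\ell_B\II_{W^1_B}\subseteq\II_{W_B}$, and that $W_B^1$ and the line $\ell_B=0$ are then unique.

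Suppose first that they exist. Multiplication by $\ell_B$ gives a map $\OO_{W^1_B}\to\OO_{W_B}$, which is split injective over $B$ because its reduction is injective. Its cokernel is the coordinate ring of $W_B\cap M_{1,B}$. Apply Lemma 2 ii) to $\alpha_j$,, with $V'$ the multiples of $\ell_B$ and $U'=\OO_{W^1_B}$. This shows that $\alpha_j$ has constant rank for $j\leq\nu-1$. For $j\geq\nu-1$ it is onto, by (2).

Conversely, let $W_B\in\Post(W)$. The ideal $\ell I_{W^1}$ is $(|W^1|+1)$-regular, and it agrees with $I_W$ in degrees at most $\nu-1$. By (2) and Lemma 2 i), the low degree part of $I_{W_B}$ generates a deformation of $\ell I_{W^1}$. Lift the free resolution of $\ell I_{W^1}$, which has length at most one. By the Hilbert--Burch theorem ([Ei], Theorem 20.15), the deformed ideal is $\ell_BI'$, where $I'$ is generated by the maximal minors of the lifted matrix. (If $W^1$ is empty, $I'$ is the unit ideal.) The ideal $I'$ is a graded deformation of $I_{W^1}$, so it defines an element of $\Post(W^1)$. For uniqueness, note that $\ell_BI'$ is determined by the low degree part of $I_{W_B}$, and $(\ell_B)$ is its double dual. This proves the claim.

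On a jet through whose support $M_1$ passes, the containment in the claim says that $\Gamma_B=[M_{1,B}]+\Gamma^1_B$, where $\Gamma^1$ is the residual jet. On any other jet it says that $\Gamma_B=\Gamma^1_B$. The lemma follows by induction on $s$.\eop

We can now carry out the main construction.

\head{Example 7.} Fix $t\geq2$ and a configuration of points $P_1,\dots,P_s$ and lines $L_1,\dots,L_m$ as in Lemma 1. Let $n_a$ be the number of its lines through $P_a$, and let $M_a$ be a general line through $P_a$.

We define a union of jets $Z$, together with two schemes $W_1$ and $W_2$. A jet has {\it kind} $(c_1,c_2)$ if it has length $c_1+c_2$ and contributes its subscheme of length $c_i$ to $W_i$. All the jets have general directions, and they are the following:
\begin{itemize}
\item a jet $\Gamma_a$ of kind $(n_a,0)$ at each $P_a$;
\item for each $a$ and each $1\leq i\leq n_a$, at least two jets of kind $(i,0)$ and at least two of kind $(i-1,1)$, supported at general points of $M_a$;
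\item at least two jets of kind $(0,1)$ at general points of each $L_b$.
\end{itemize}
If $t>2$, we add to $Z$ another $t-2$ general points of $L_1$, and call them $W_3,\dots,W_t$.

For a jet $\Gamma$, the module $\omega_\Gamma$ is isomorphic to $\OO_\Gamma$. So $\omega_Z$ has a filtration with successive quotients $\OO_{W_1},\dots,\OO_{W_t}$. Let $w$ be the frame that Lemma 5 attaches to it.

Consider the following three sequences of lines, in which $M_a^{n_a}$ stands for $n_a$ consecutive copies of $M_a$:
$$\begin{array}{ll}
\hbox{for } Z: & L_1,\dots,L_m,\ M_1^{n_1},\dots,M_s^{n_s};\\[2pt]
\hbox{for } W_1: & M_1^{n_1},\dots,M_s^{n_s};\\[2pt]
\hbox{for } W_2: & L_1,\dots,L_m,\ M_1,\dots,M_s.
\end{array}$$
We choose the numbers of jets so that all three are steep, working backwards. For $a=s,\dots,1$ in turn, do the following.
\begin{itemize}
\item For $i=n_a,\dots,2$, add jets of kind $(i,0)$ on $M_a$ until (2) holds for the $i$-th copy of $M_a$ in the first two sequences.
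\item Add jets of kind $(0,1)$ on $M_a$ until (2) holds for $M_a$ in the third sequence.
\item Add jets of kind $(1,0)$ on $M_a$ until (2) holds for the first copy of $M_a$ in the first two sequences.
\end{itemize}
Finally, add jets of kind $(0,1)$ on $L_m,\dots,L_1$, in this order, until (2) holds for these lines as well. Each addition increases the left side of the inequality being treated, leaves its right side unchanged, and does not affect the inequalities already achieved.

Let $\mathcal D$ be the functor of deformations of $Z$ and of the filtration that appears in Lemma 5, so that $\Fr(Z,w)\sim\mathcal D$. We now compute $\mathcal D$.

On a jet, write $\omega_{\Gamma_B}\cong B[\eta]/(q)$ with $q$ monic. A submodule with flat quotient corresponds to a factorization $q=q_1q_2$ into monic polynomials. In other words, deforming the filtration means writing the divisor $\Gamma_B$ as the sum of its $W_1$-part and its $W_2$-part. The single points $W_3,\dots,W_t$ impose no condition.

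By Lemma 6, an element of $\mathcal D$ determines the following deformed lines, whose subscript $B$ we omit:
$$L_b,\ M_{a,i}\ \hbox{ from } Z;\qquad M'_{a,i}\ \hbox{ from } W_1;\qquad L''_b,\ M''_a\ \hbox{ from } W_2.$$
Here $i$ numbers the copies of $M_a$. The conditions defining $\mathcal D$ are that each $\Gamma_B$, its $W_1$-part and its $W_2$-part are the divisors prescribed by Lemma 6. So the lines must satisfy the following equalities of divisors:
$$\begin{array}{lll}
\hbox{kind $(0,1)$ on $L_b$:} & [L_b]=[L''_b]; & (3)\\[4pt]
\hbox{kind $(i,0)$ on $M_a$, away from $P_a$:} & \sum_{l\leq i}[M_{a,l}]=\sum_{l\leq i}[M'_{a,l}]; & (4)\\[4pt]
\hbox{kind $(i-1,1)$ on $M_a$:} & \sum_{l\leq i}[M_{a,l}]=\sum_{l<i}[M'_{a,l}]+[M''_a]; & (5)\\[4pt]
\hbox{the jet $\Gamma_a$:} & \sum_{L_b\ni P_a}[L_b]=\sum_{l\leq n_a}[M'_{a,l}]. & (6)
\end{array}$$
Two lines over $B$ coincide if they share two $B$-points with distinct reductions, and each of (3), (4) and (5) holds at two or more jets. So (3) gives $L_b=L''_b$. By induction on $i$, cancelling common divisors, (4) gives $M_{a,i}=M'_{a,i}$. Then (5) gives $M_{a,i}=M''_a$ for every $i$. Thus all the deformations of $M_a$ are one and the same line $M_{a,B}$. Conversely, if these equalities of lines hold, then so do (3), (4) and (5).

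For the jets on $M_a$, take $\eta$ to be an affine equation of $M_{a,B}$. A jet of length $c$ then deforms to $\{\xi=p(\eta),\ \eta^c=0\}$. We conclude that an element of $\mathcal D$ consists of
\begin{itemize}
\item deformations of the lines $L_b$ and $M_a$,
\item deformations of the points of $Z$ that were placed at general points of the $L_b$, remaining on these lines,
\item a polynomial $p$ for each of the other jets,
\end{itemize}
subject only to (6). Let $p_a$ be the polynomial of $\Gamma_a$. On the curve $\xi=p_a(\eta)$, write $[L_b]=\{\eta=\eta_{ab}\}$ for each $L_b\ni P_a$. Then (6) becomes
$$\prod_{L_b\ni P_a}(\eta-\eta_{ab})=\eta^{n_a}. \eqno(7)$$

The $\eta_{ab}$ are elements of the ring pro-representing $\mathcal D$, and (7) gives $\eta_{ab}^{\,n_a}=0$. So they generate a nilpotent ideal. The subfunctor on which they vanish is defined by the condition that, for each $a$, every $L_b\ni P_a$ passes through the $B$-point $(\xi,\eta)=(p_a(0),0)$. This subfunctor is smooth over $\Inc$. Indeed, its remaining data are a line $M_{a,B}$ through each deformed point, the other coefficients of the polynomials, and points on the lines, and all of these deform freely.

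\medskip
Lemma 4 now gives a level algebra $A$ of codimension 3 and type $t$ with $\Oh_A\sim\mathcal D$. Together with Lemma 1, this proves our main result.

\head{Theorem 8.} {\it Let $t\geq2$, let $X$ be a scheme of finite type over $\mathbb Z$, and let $x\in X(k)$. Then there are a level algebra $A$ of codimension 3 and type $t$, integers $u,v\geq0$, and a nilpotent ideal $\mathfrak n$ such that
$$\Oh_A[[y_1,\dots,y_u]]/\mathfrak n\ \cong\ \Oh_{X,x}[[z_1,\dots,z_v]].$$
In particular, $(\Oh_A)_{\rm red}\sim(\Oh_{X,x})_{\rm red}$.}

\medskip
Taking for $X$ the scheme $\mathrm{Spec}\,\mathbb Z[\epsilon]/(\epsilon^2)$, a union of coordinate subspaces, or $\mathrm{Spec}\,\mathbb F_p$, we obtain the following.

\head{Corollary 9.} {\it For every $t\geq2$, the schemes $\Lev(h)$ of codimension 3 and type $t$ can have generically non-reduced components. They can also have arbitrarily many components through one point, with arbitrarily large differences in dimension. If $k$ has characteristic $p>0$, there is a level $k$-algebra of codimension 3 and type $t$ that has no graded flat lift to characteristic zero.}

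\head{Remark 10.} i). The simplest instance of Example 7 consists of two lines and their common point. There (7) reads $\eta_{11}+\eta_{12}=\eta_{11}\eta_{12}=0$, and $\eta_{11},\eta_{12}$ can be taken among the free coordinates of the data. So $\Oh_A\sim\Lambda[\epsilon]/(\epsilon^2)$. In particular, the nilpotent ideal in Theorem 8 is really present in our construction.

ii). These pathologies are independent of those found in [Za]. Every algebra of Lemma 3 has the Weak Lefschetz Property, and hence a unimodal $h$-vector. Indeed, multiplication by $x_r$ from $A_i$ to $A_{i+1}$ is injective for $i\leq e-n$, where $A$ agrees with $R/I_Z$. It is surjective for $i\geq n-1$, where $\alpha_i$ is onto.

iii). Since $\Lev(h)$ is open in the multigraded Hilbert scheme, Theorem 8 and Corollary 9 also hold for the Hilbert schemes of homogeneous artinian ideals in three variables. They concern graded deformations only, and do not decide whether the Hilbert scheme of points of $\mathbb A^3$ is reduced.

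\head{Question 11.} Can the nilpotent ideal be removed from Theorem 8? That is, do level algebras of codimension 3 satisfy Murphy's law exactly?

\bigskip
In the last part of the paper we turn to Gorenstein algebras. In $\PP^3$ it is already a non-trivial condition for two lines to meet, so we can work with reduced points, and no nilpotents are introduced.

A {\it stick figure} in $\PP^{r-1}$ is a finite set $C$ of distinct lines, no three of which pass through one point. Let $\mathcal L(C)$ be the functor of deformations of these lines in which any two lines that meet over $k$ continue to meet in a $B$-point.

\head{Lemma 12.} {\it Let $r\geq4$. For every configuration as in Lemma 1, there is a stick figure $C\subset\PP^{r-1}$ with $\mathcal L(C)\sim\Inc$.}

\pf Choose general affine coordinates in the plane, and write $P_a=(u_a,v_a)$ and $L_b=\{f_bu+g_bv+c_b=0\}$. Then the $u_a$ are distinct, the $v_a$ are distinct, and $f_bg_b\neq0$. In the linear space $\PP^3$ spanned by basis vectors $e_1,\dots,e_4$, with coordinates $z_1,\dots,z_4$, consider the lines
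$$E_1=\langle e_1,e_2\rangle,\qquad E_2=\langle e_3,e_4\rangle,\qquad D_0=\langle e_1,e_3\rangle,\qquad D_a=\langle u_ae_1+e_2,\ v_ae_3+e_4\rangle,$$
$$T_b=\{z_4=\sigma_bz_2,\ \ f_bz_1+g_bz_3/\sigma_b+c_bz_2=0\},$$
where the $\sigma_b\in k^*$ are general.

The lines $D_0$ and $D_a$ are pairwise disjoint, and each of them meets $E_1$ and $E_2$. The lines $E_1$, $E_2$ and $T_b$ are pairwise disjoint, and each $T_b$ meets $D_0$. The line $D_a$ meets the plane $z_4=\sigma_bz_2$ at the point $(u_a:1:\sigma_bv_a:\sigma_b)$, so it meets $T_b$ if and only if $P_a\in L_b$. The intersection graph is bipartite, and hence these lines form a stick figure $C$.

In any element of $\mathcal L(C)$, a change of basis restores $E_1$, $E_2$ and $D_0$ to the form above. Such changes of basis lift along surjections of test rings. So $\mathcal L(C)$ is equivalent to the subfunctor in which these three lines are fixed.

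In this subfunctor $D_a$ meets $E_1$ and $E_2$, so it has the displayed form for unique $u_a,v_a\in B$. The line $T_b$ meets two disjoint lines of $\PP^3$, so it lies in $\PP^3$. It spans a plane with $D_0$, so it has the displayed form for a unique $\sigma_b$ and a unique deformation of $L_b$. The remaining conditions are exactly the incidences $P_a\in L_b$. Thus the subfunctor is $\Inc$ with the free parameters $\sigma_b$ adjoined.\eop

\head{Proposition 13.} {\it For every stick figure $C\subset\PP^{r-1}$, there is a finite set of reduced points $Z$ spanning $\PP^{r-1}$ with $\Post(Z)\sim\mathcal L(C)$.}

\pf Let $L_1,\dots,L_m$ now denote the lines of $C$. Let $\II_i$ be the ideal sheaf of $C_i=L_1\cup\dots\cup L_i$, with $\II_0=\OO$. Then $\II_{i-1}/\II_i\cong\OO_{L_i}(-d_i)$, where $d_i$ is the number of earlier lines that meet $L_i$. Choose $\rho\geq m$ such that all the $\II_i$ are $\rho$-regular.

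Let $Y$ be a set of $\dim R_\rho$ general points of $\PP^{r-1}$. No non-zero form of degree at most $\rho$ vanishes on $Y$, and the restriction $H^0(\II_m(j))\to k^Y$ has maximal rank for every $j$. Choose $\theta_{m+1}\geq\rho$ such that this restriction is onto for $j\geq\theta_{m+1}$, and put $\theta_i=\theta_{i+1}+2$ for $1\le i\leq m$. Let $Z_i$ be a set of $\theta_i-d_i+1$ points of $L_i$ lying on no other line of $C$. Put
$$Z=Z_1\cup\dots\cup Z_m\cup Y,\qquad U_i=Z_{i+1}\cup\dots\cup Z_m\cup Y.$$
The restriction $H^0(\OO_{L_i}(j-d_i))\to k^{Z_i}$ is injective for $j\leq\theta_i$ and onto for $j\geq\theta_i$. By induction on $i$, ascending for (a) and descending for (b), we get:
\begin{itemize}
\item[(a)] for $j\leq\theta_i$, a form of degree $j$ that vanishes on $Z_1\cup\dots\cup Z_i$ vanishes on $C_i$;
\item[(b)] for $j\geq\theta_{i+1}$, the restriction $H^0(\II_i(j))\to k^{U_i}$ is onto.
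\end{itemize}
We will show that $Z_B\in\Post(Z)$ if and only if there is an element of $\mathcal L(C)$ with $Z_{i,B}\subset L_{i,B}$ for all $i$. The lines are determined by the points, and points on given lines deform freely, so this will prove the proposition.

Suppose that such lines exist. The union $C_{i,B}$ of the first $i$ of them is flat: its structure sheaf is the kernel of the surjection from the sum of the structure sheaves of the lines onto that of the nodes. So for $j\geq\rho$, the module $V'=H^0(\II_{i,B}(j))$ is a direct summand of the forms of degree $j$, and it reduces to $H^0(\II_i(j))$.

If $\theta_{i+1}\leq j\leq\theta_i$, apply Lemma 2 ii) with this $V'$ and $U'=B^{U_i}$. By (a) and (b), $\alpha_j$ has constant rank. For $j\geq\theta_1$, $\alpha_j$ is onto. For $\rho\leq j\leq\theta_{m+1}$, either $H^0(\II_m(j))\to k^Y$ is onto, and the same argument applies with $i=m$, or $\alpha_j$ is injective over $k$. For $j\leq\rho$, $\alpha_j$ is injective over $k$. Hence $Z_B\in\Post(Z)$.

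Conversely, let $Z_B\in\Post(Z)$. By (b), the ideal of $C_i\cup U_i$ is $(\theta_{i+1}+1)$-regular. By (a), it agrees with $I_Z$ in degrees at most $\theta_{i+1}+2$. So Lemma 2 i) gives a deformation of $C_i\cup U_i$ that contains $Z_B$. Since $C_i$ and $U_i$ are disjoint, we obtain a deformation $C_{i,B}$ of $C_i$ containing $Z_{1,B},\dots,Z_{i,B}$.

By (a), the forms of degree $\rho$ vanishing on $C_{i,B}$ are exactly those vanishing on $Z_{1,B},\dots,Z_{i,B}$. These forms generate $\II_{i,B}$, so $C_{i-1,B}\subseteq C_{i,B}$. The sheaf $\mathcal N_i=\II_{i-1,B}/\II_{i,B}$ is then a deformation of $\OO_{L_i}(-d_i)$. It is flat and locally cyclic, so its annihilator defines a deformation $L_{i,B}\subseteq C_{i,B}$ of $L_i$. Away from $C_{i-1}$ this line coincides with $C_{i,B}$, so it contains $Z_{i,B}$.

Finally, the restriction map $\mathcal N_i\to\OO_{L_{i,B}}$ is injective modulo $\mathfrak m$, so its cokernel is flat. This cokernel is the structure sheaf of $L_{i,B}\cap C_{i-1,B}$. Near a node $L_l\cap L_i$ with $l<i$, we have $C_{i-1,B}=L_{l,B}$, since both are flat with the same reduction and one contains the other. Therefore $L_{l,B}$ and $L_{i,B}$ meet in a $B$-point.\eop

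Give this set $Z$ a frame consisting of a single generator $w_1$ of $\omega_Z$, in degree 0. Any lift of $w_1$ identifies $\beta_j$ with $\alpha_j$, so $\Fr(Z,w)$ is smooth over $\Post(Z)$. Lemmas 1, 3 and 12 and Proposition 13 now give our second main result.

\head{Theorem 14.} {\it For every $r\geq4$, Gorenstein algebras of codimension $r$ satisfy Murphy's law. That is, for every scheme $X$ of finite type over $\mathbb Z$ and every $x\in X(k)$, there is a graded artinian Gorenstein $k$-algebra $A$ of codimension $r$ with $\Oh_A\sim\Oh_{X,x}$.}

\head{Remark 15.} i). Taking $X=\mathrm{Spec}\,\mathbb Z/p^c$, we see that in characteristic $p$, for every $c\geq1$, some Gorenstein algebra of codimension 4 has a graded lift to $\Lambda/p^c$ but none to $\Lambda/p^{c+1}$. By Remark 10 ii), the algebras of Theorem 14 have the Weak Lefschetz Property, so this property gives no control over their deformations.

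ii). Lemma 12 and Proposition 13 also prove Murphy's law for the schemes parametrizing reduced points of $\PP^3$ with a given Hilbert function. In $\PP^2$ these schemes are smooth, by the Hilbert--Burch theorem.

iii). Our theorems leave open the characterization of the $h$-vectors of codimension 3 level algebras. They show that such a characterization cannot come, as Stanley's did, from a description of all these algebras by free parameters.

\bigskip\bigskip
\noindent{\bf\Large References}

\medskip\small\noindent
[Bo] M. Boij: {\it Components of the space parametrizing graded Gorenstein Artin algebras with a given Hilbert function}, Pacific J. Math. 187 (1999), 1--11.\\{}
[BI] M. Boij and A. Iarrobino: {\it Reducible family of height three level algebras}, J. Algebra 321 (2009), 86--104.\\{}
[BE] D.A. Buchsbaum and D. Eisenbud: {\it Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977), 447--485.\\{}
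[Da] E.D. Davis: {\it 0-dimensional subschemes of $\PP^2$: new application of Castelnuovo's function}, Ann. Univ. Ferrara 32 (1986), 93--107.\\{}
[Di] S.J. Diesel: {\it Irreducibility and dimension theorems for families of height 3 Gorenstein algebras}, Pacific J. Math. 172 (1996), 365--397.\\{}
[Ei] D. Eisenbud: {\it Commutative Algebra with a View Toward Algebraic Geometry}, Graduate Texts in Math. 150, Springer (1995).\\{}
[Er] D. Erman: {\it Murphy's law for Hilbert function strata in the Hilbert scheme of points}, Math. Res. Lett. 19 (2012), 1277--1281.\\{}
[Go] G. Gotzmann: {\it Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. 158 (1978), 61--70.\\{}
[HS] M. Haiman and B. Sturmfels: {\it Multigraded Hilbert schemes}, J. Algebraic Geom. 13 (2004), 725--769.\\{}
[Ia] A. Iarrobino: {\it Punctual Hilbert schemes}, Mem. Amer. Math. Soc. 188 (1977).\\{}
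[IK] A. Iarrobino and V. Kanev: {\it Power Sums, Gorenstein Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer (1999).\\{}
[IS] A. Iarrobino and H. Srinivasan: {\it Artinian Gorenstein algebras of embedding dimension four: components of $\PP\mathrm{Gor}(H)$ for $H=(1,4,7,\dots,1)$}, J. Pure Appl. Algebra 201 (2005), 62--96.\\{}
[Je] J. Jelisiejew: {\it Pathologies on the Hilbert scheme of points}, Invent. Math. 220 (2020), 581--610.\\{}
[Kl1] J.O. Kleppe: {\it The smoothness and the dimension of PGor$(H)$ and of other strata of the punctual Hilbert scheme}, J. Algebra 200 (1998), 606--628.\\{}
[Kl2] J.O. Kleppe: {\it Maximal families of Gorenstein algebras}, Trans. Amer. Math. Soc. 358 (2006), 3133--3167.\\{}
[Kl3] J.O. Kleppe: {\it Families of Artinian and one-dimensional algebras}, J. Algebra 311 (2007), 665--701.\\{}
[La] L. Lafforgue: {\it Chirurgie des grassmanniennes}, CRM Monograph Series 19, Amer. Math. Soc. (2003).\\{}
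[LV] S.H. Lee and R. Vakil: {\it Mn\"ev--Sturmfels universality for schemes}, in: A Celebration of Algebraic Geometry, Clay Math. Proc. 18 (2013), 457--468.\\{}
[MS] D. Maclagan and G.G. Smith: {\it Smooth and irreducible multigraded Hilbert schemes}, Adv. Math. 223 (2010), 1608--1631.\\{}
[Sc] M. Schlessinger: {\it Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968), 208--222.\\{}
[St] R. Stanley: {\it Hilbert functions of graded algebras}, Adv. Math. 28 (1978), 57--83.\\{}
[Va] R. Vakil: {\it Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.\\{}
[Za] F. Zanello: {\it A non-unimodal codimension 3 level $h$-vector}, J. Algebra 305 (2006), 949--956.

\end{document}
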